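\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vk}{vk}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\D}{{\mathcal D}}

\title{Stresses, $\ell^2$-homology, and the embedding conjecture of Davis and Okun for flag complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A simplicial complex is flag if every clique of its graph is a face. We prove the top-dimensional embedding conjecture of Davis and Okun: if a $(d-1)$-dimensional flag complex embeds in $\Sp^{2d-2}$, then the $d$-th $\ell^2$-Betti number of its right-angled Coxeter group is zero. It is enough to assume that the mod $2$ van Kampen obstruction vanishes, and the conclusion also holds over $\F$. We deduce that $f_{d-1}\le 2f_{d-2}$ for every $(d-1)$-dimensional complex in $\Sp^{2d-2}$ whose graph has no clique of size $d+1$. The constant $2$ is optimal. For balanced complexes this inequality was conjectured by Kalai, Nevo, and Novik.
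\end{abstract}

\section{Introduction}

This paper concerns obstructions to embedding flag complexes in spheres. A flag complex $\Delta$ determines a right-angled Coxeter group $W_\Delta$, which has an involution for each vertex and a commutation relation for each edge. Through this group, $\Delta$ acquires a sequence of $\ell^2$-Betti numbers $b_i^{(2)}(W_\Delta)$.

A triangle-free planar graph on $n\geq 3$ vertices has at most $2n-4$ edges. Davis and Okun \cite{DO} proved a homological strengthening of this fact: such a graph satisfies $b_2^{(2)}(W_\Delta)=0$. As part of their program on the Singer conjecture, they predicted that $\ell^2$-homology obstructs embeddings in all dimensions. In the range of van Kampen's obstruction, their prediction says that a $(d-1)$-dimensional flag complex in $\Sp^{2d-2}$ has $b_d^{(2)}(W_\Delta)=0$. To our knowledge, this was open for every $d\geq 3$.

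Our approach bears some resemblance to the work of Klee and Novik \cite{KN} on balanced complexes. Building on Kalai \cite{Kalai}, they control face numbers through stresses, and they study stresses by selecting colors and passing to links. A flag complex usually has no proper $d$-coloring; we color the Davis complex of $W_\Delta$ instead. The edges of that cube complex are colored by the vertices of $\Delta$, and each color defines a parity function on $W_\Delta$. We use these functions to remove the colors of a facet one at a time, moving to a link at each step.

The results are as follows; the definitions are in Sections 2 and 3.

\begin{itemize}
\item In Section 3 we introduce stresses with values in a division ring of characteristic $2$, and state that a complex with vanishing van Kampen obstruction and no $(d+1)$-clique has no such stress, see Theorem \ref{stress-free}.

\item In Section 4 we prove a parity formula. It identifies one coefficient of an infinite cycle in the Davis complex with a van Kampen number of $\Delta$, provided that the cycle meets its image under a point reflection in a bounded set, see Proposition \ref{parity}.

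\item In Section 5 we construct a left order that is reversed by the point reflection, see Lemma \ref{order}. Expanding a stress as a series in this order gives a cycle to which the parity formula applies. This proves Theorem \ref{stress-free}.

\item In Section 6 we deduce the conjecture of Davis and Okun (Theorem \ref{main}) and the sharp inequality $f_{d-1}\le 2f_{d-2}$ (Theorem \ref{faces}).
\end{itemize}

Several ideas come from elsewhere. The parity formula is a combinatorial relative of Arnold's lemma \cite{Arnold}, which compares the intersection of a cycle with its mirror image to its intersection with the fixed set. The principle that a self-pairing in characteristic $2$ can detect individual coefficients is central to the work of Papadakis and Petrotou \cite{PP}. The study of $\ell^2$-homology through one-sided infinite series follows Kielak \cite{Kielak}. We also depend on theorems of Gr\"ater and of Jaikin-Zapirain, which are stated in Section 2.3.

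\section{Preliminaries}

\subsection{Simplicial complexes and the van Kampen obstruction}

Throughout, $d\geq 2$ and $\Delta$ is a finite $(d-1)$-dimensional simplicial complex on a totally ordered set $V$ of $n$ vertices. The number of $i$-dimensional faces is $f_i=f_i(\Delta)$. We do not assume that $\Delta$ is pure: a \textit{facet} will mean a face with $d$ vertices, and a \textit{ridge} a face with $d-1$ vertices.

We call $\Delta$ \textit{$K_{d+1}$-free} if its graph has no clique of size $d+1$. This holds if $\Delta$ is flag. It also holds if $\Delta$ is \textit{balanced}, that is, if its graph is $d$-colorable.

A \textit{symmetric cycle} is a family of elements $\Omega_{F,G}\in\F$, indexed by ordered pairs of facets, such that
\begin{enumerate}
\item[(C1)] $\Omega_{F,G}=\Omega_{G,F}$;
\item[(C2)] $\Omega_{F,G}=0$ whenever $F\cap G\neq\emptyset$;
\item[(C3)] $\sum_{F\supset R}\Omega_{F,G}=0$ for every ridge $R$ and every facet $G$.
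\end{enumerate}
These are the top-dimensional mod $2$ cycles of the deleted product of $\Delta$ that are invariant under exchanging the factors. For facets $F=\{u_1<\dots<u_d\}$ and $G=\{v_1<\dots<v_d\}$, write $F\prec G$ if $u_1<v_1<u_2<v_2<\dots<u_d<v_d$. The \textit{van Kampen number} of $\Omega$ is
\[
\vk(\Omega):=\sum_{F\prec G}\Omega_{F,G}\in\F .
\]
It counts, with weights $\Omega$, the crossings of disjoint facets when $V$ is placed on the moment curve in $\R^{2d-2}$. The \textit{mod $2$ van Kampen obstruction of $\Delta$ vanishes} if $\vk(\Omega)=0$ for every symmetric cycle $\Omega$. The next result is classical; see \cite{vK} and \cite[Appendix D]{MTW}.

\begin{theorem}\label{vK}
If $\Delta$ embeds topologically in $\R^{2d-2}$, or equivalently in $\Sp^{2d-2}$, then its mod $2$ van Kampen obstruction vanishes.
\end{theorem}

\subsection{Right-angled Coxeter groups}

Our reference for this subsection is \cite{Davis}. Let
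\[
W=W_\Delta:=\langle\, s_v\ (v\in V)\mid s_v^2=1,\ \ s_us_v=s_vs_u \mbox{ for } \{u,v\}\in\Delta\,\rangle .
\]
For a clique $F$ of the graph of $\Delta$, the subgroup $W_F$ generated by the $s_v$ with $v\in F$ is isomorphic to $\F^{|F|}$. Put $s_F:=\prod_{v\in F}s_v$.

For $v\in V$, let $\chi_v:W\to\F$ be the homomorphism that sends $s_v$ to $1$ and all other generators to $0$. Let $\Gamma:=\bigcap_v\ker\chi_v$. This is a normal subgroup of index $2^n$, and it meets every conjugate of every $W_F$ trivially.

The \textit{Davis complex} $\Sigma$ is the CAT(0) cube complex whose cubes are the cosets $wW_F$, where $w\in W$ and $F$ is a clique. The group $W$ acts on $\Sigma$ from the left, and $\Gamma$ acts freely. The quotient $\Gamma\backslash\Sigma$ is a special cube complex, so $\Gamma$ embeds in a right-angled Artin group \cite{HW}. Hence $\Gamma$ is residually torsion-free nilpotent \cite{DK}. In particular, it has a total order that is invariant under both left and right multiplication (a \textit{bi-order}).

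If $\Delta$ is flag, then $\Sigma$ has dimension $d$. In this case $b_d^{(2)}(W)$ is $2^{-n}$ times the von Neumann $\Gamma$-dimension of the space of square-summable $d$-cycles of $\Sigma$.

\begin{lemma}\label{fixed}
Let $\Delta$ be $K_{d+1}$-free, let $F_0$ be a facet, let $w_0\in W$, and put $s=w_0s_{F_0}w_0^{-1}$. Then $w_0W_{F_0}$ is the only left coset of $W_{F_0}$ that is preserved by $s$. Moreover, no nontrivial element of $\Gamma$ commutes with $s$.
\end{lemma}

\begin{proof}
The clique $F_0$ is maximal, so $w_0W_{F_0}$ is a maximal cube of $\Sigma$. The involution $s$ acts on this cube as the antipodal map. Thus the center of the cube is an isolated fixed point of $s$. Fixed sets of isometries of a CAT(0) space are convex, so $s$ has no other fixed point. If $s$ preserves a cube, then it fixes the center of that cube, and the first claim follows.

If $\gamma\in\Gamma$ commutes with $s$, then $s$ preserves $\gamma w_0W_{F_0}$. Hence $\gamma\in\Gamma\cap w_0W_{F_0}w_0^{-1}=\{1\}$.
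\end{proof}

\subsection{Orders and division rings}

A \textit{left order} on $\Gamma$ is given by a subsemigroup $P$ such that $\Gamma$ is the disjoint union of $P$, $P^{-1}$, and $\{1\}$; one sets $g<h$ if $g^{-1}h\in P$. The order is \textit{Conradian} if for all $g,h\in P$ there is $k\geq1$ with $g^{-1}hg^k\in P$.

Let $\F((\Gamma,P))$ be the space of formal sums $\sum_{\gamma}c_\gamma\gamma$, with $c_\gamma\in\F$, whose support is well-ordered. It is a left module over the group algebra $\F\Gamma$. If $P$ defines a bi-order, then this space is a division ring, the Malcev--Neumann ring. We fix a bi-order $P_0$ once and for all, and let $\D$ be the division subring of $\F((\Gamma,P_0))$ generated by $\F\Gamma$. The $\ell^2$-Betti numbers over $\F$ are defined by
\[
b_i^{(2)}(W;\F):=2^{-n}\dim_\D H_i(\Gamma;\D),
\]
see \cite{AOS1}.

The main theorem of Gr\"ater \cite{Grater} says that if the rational closure of a group algebra in the endomorphism ring of the series space is a division ring for one Conradian left order, then the same division ring is obtained for all of them. Since bi-orders are Conradian, this gives the following.

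\begin{theorem}\label{grater} {\rm\cite{Grater}}
For every Conradian left order $P$ on $\Gamma$, the action of $\F\Gamma$ on $\F((\Gamma,P))$ extends to a left $\D$-module structure.
\end{theorem}

To return to characteristic zero, we use the universality of the Hughes-free division ring of $\Q\Gamma$ \cite{Jaikin}, together with the fact that this ring computes von Neumann rank \cite{JL}.

\begin{theorem}\label{jaikin} {\rm\cite{Jaikin,JL}}
Let $\Gamma$ be a finitely generated residually torsion-free nilpotent group, and let $\Q\Gamma\to E$ be a homomorphism to a division ring. Then the von Neumann rank of any matrix over $\Q\Gamma$ is at least the rank of its image over $E$.
\end{theorem}

\section{Embeddings and stresses}

\subsection{History}

The Singer conjecture predicts that the $\ell^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension. Davis and Okun \cite{DO} proved it for the manifolds of dimension at most four that arise from right-angled Coxeter groups. Their inductive program leads to the prediction that $b_d^{(2)}(W_\Delta)=0$ for flag complexes in $\Sp^{2d-2}$. Its top-dimensional form is the following.

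\begin{conjecture}\label{conj} {\rm(Davis--Okun \cite{DO})}
If a $(d-1)$-dimensional flag complex $\Delta$ embeds in $\Sp^{2d-2}$, then $b_d^{(2)}(W_\Delta)=0$.
\end{conjecture}

The case $d=2$ is proved in \cite{DO}, using the theory of $3$-manifolds. In higher dimensions, the closest earlier result that we know is due to Avramidi, Davis, Okun, and Schreve \cite{ADOS}. They proved that if a $(d-1)$-dimensional flag complex $L$ has $H_{d-1}(L;\F)\neq0$, then the complex obtained by doubling every vertex of $L$ has a nonzero van Kampen obstruction. This gives the conjecture for such doubled complexes, whose Coxeter groups are commensurable with right-angled Artin groups. Recent work of Avramidi, Okun, and Schreve \cite{AOS2} computes $b_i^{(2)}(W_\Delta;\F)$ for flag triangulations of the torus. It also reduces the $\F$-version of the Singer conjecture for PL flag spheres to minimal triangulations.

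There is a parallel line of work on face numbers. Adiprasito \cite{Adiprasito} proved the Gr\"unbaum--Kalai--Sarkaria inequality $f_{d-1}\le(d+1)f_{d-2}$ for complexes that PL embed in $\R^{2d-2}$. Kalai, Nevo, and Novik \cite{KNN} made a conjecture on balanced shifting whose numerical consequence is that, for balanced complexes, the factor $d+1$ can be replaced by $2$. They proved it for bipartite planar graphs.

\subsection{The stress-freeness theorem}

\begin{definition}\label{def-stress}
Let $N$ be a left $\F\Gamma$-module. An \textit{$N$-stress} on $\Delta$ is a family of functions $\omega_F:W\to N$, one for each facet $F$, such that for all $w\in W$:
\begin{enumerate}
\item[(S1)] $\omega_F(\gamma w)=\gamma\,\omega_F(w)$ for $\gamma\in\Gamma$;
\item[(S2)] $\omega_F(ws_v)=\omega_F(w)$ for $v\in F$;
\item[(S3)] $\sum_{F\supset R}\omega_F(w)=0$ for every ridge $R$.
\end{enumerate}
\end{definition}

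Thus a stress puts equivariant weights on the cubes $wW_F$, and these weights are in equilibrium at each cube $wW_R$.

For a face $F$, the group $\Gamma$ acts freely on $W/W_F$ with $2^{n-|F|}$ orbits. Hence a family that satisfies (S1) and (S2) is the same as a column vector in $N^m$. The left side of (S3) is $\Gamma$-equivariant and depends only on $wW_R$. So (S3) is a system $A\omega=0$, where $A$ is an $m'\times m$ matrix over $\F\Gamma$ and
\begin{equation}\label{sizes}
m=2^{n-d}f_{d-1},\qquad m'=2^{n-d+1}f_{d-2}.
\end{equation}
If $\Delta$ is flag, then $A$ is the top boundary matrix of $\Sigma$ modulo $2$, and the space of $N$-stresses is $H_d(\Gamma;N)$.

\begin{theorem}\label{stress-free}
Let $\Delta$ be a $K_{d+1}$-free complex of dimension $d-1$ whose mod $2$ van Kampen obstruction vanishes. Then every $\D$-stress on $\Delta$ is zero.
\end{theorem}

The proof occupies the next two sections.

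\section{A parity formula}

A \textit{mod $2$ cycle} is a family of functions $z_F:W\to\F$, indexed by the facets, that satisfies (S2) and (S3). No equivariance is required, and the support may be infinite. For $w\in W$, we write $z(w):=\sum_Fz_F(w)\,F$. By (S3), this is a simplicial cycle of $\Delta$.

\begin{proposition}\label{parity}
Let $\Delta$, $F_0$, $w_0$, and $s$ be as in Lemma \ref{fixed}. Let $z$ be a mod $2$ cycle such that $z(w)$ and $z(sw)$ are both nonzero for only finitely many $w\in W$. Then
\[
\Omega_{F,G}:=\sum_{w\in W}z_F(w)\,z_G(sw)
\]
is a symmetric cycle, and $\vk(\Omega)=z_{F_0}(w_0)$.
\end{proposition}

We first write the van Kampen number as a bilinear form. Let $C_k$ be the $\F$-vector space with a basis consisting of all $k$-element subsets of $V$; we identify it with $\bigwedge^k\F^V$. For $k\geq1$, an element of $C_k$ is a \textit{cycle} if its simplicial boundary in $C_{k-1}$ is zero. For $H\subseteq V$, define a linear map $\iota_H$ by $\iota_HF=F\setminus H$ if $H\subseteq F$, and $\iota_HF=0$ otherwise. So $\iota_Ha$ is the link of $H$ in the chain $a$.

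Let $\beta$ be the $V\times V$ matrix over $\F$ with $\beta_{uv}=1$ if $u<v$, and $\beta_{uv}=0$ otherwise. Define a bilinear form $\Lambda$ on each $C_k$ by
\[
\Lambda(F,G):=\det(\beta_{uv})_{u\in F,\,v\in G},\qquad \Lambda(\emptyset,\emptyset):=1 .
\]

\begin{lemma}\label{form} The form $\Lambda$ has the following properties.
\begin{enumerate}
\item For disjoint facets $F$ and $G$, we have $\Lambda(F,G)=1$ if and only if $F\prec G$.
\item If $k\geq 1$ and $a,b\in C_k$ are cycles, then
\[
\Lambda(a,b)+\Lambda(b,a)=\sum_{\emptyset\neq H\subseteq V,\ |H|\le k}\Lambda(\iota_Ha,\iota_Hb).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The rows of $(\beta_{uv})_{u\in F,v\in G}$ are indicator vectors of final segments of $G$. They are independent if and only if these segments have sizes $d,d-1,\ldots,1$. For disjoint $F$ and $G$, this means that $F\prec G$, which proves Part 1.

For Part 2, let $U\subset\F^V$ be the subspace of vectors with coordinate sum zero. The cycles in $C_k$ are spanned by the boundaries of $(k+1)$-element sets, and the boundary of $\{u_0,\ldots,u_k\}$ is $(u_0+u_1)\wedge\dots\wedge(u_0+u_k)$. Hence $a,b\in\bigwedge^kU$.

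The form $\Lambda$ is the $k$-th exterior power of the bilinear form $\beta$. We have $\beta^T=\beta+I+J$, where $I$ is the identity matrix and $J$ is the all-ones matrix, and the form $J$ vanishes on $U$. Therefore $\Lambda(b,a)$ is the value at $(a,b)$ of the $k$-th exterior power of $\beta+I$. Expanding determinants over $\F$ gives
\[
\det\bigl((\beta+I)_{uv}\bigr)_{u\in F,\,v\in G}=\sum_{H\subseteq F\cap G}\Lambda(F\setminus H,\,G\setminus H).
\]
Thus $\Lambda(b,a)=\sum_H\Lambda(\iota_Ha,\iota_Hb)$, and the term with $H=\emptyset$ is $\Lambda(a,b)$.
\end{proof}

\noindent\textit{Proof of Proposition \ref{parity}: }
By assumption, all sums over $W$ below have finitely many nonzero terms. The substitution $w\mapsto sw$ gives (C1), and (S3) gives (C3). If $v\in F\cap G$, then $w\mapsto ws_v$ is a fixed-point-free involution of $W$ that preserves $z_F(w)z_G(sw)$. This gives (C2). So $\Omega$ is a symmetric cycle.

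For $T\subseteq F_0$, put
\[
W^T:=\{w\in W:\chi_v(w)=0\mbox{ for all }v\in T\},\qquad
Y(T):=\sum_{w\in W^T}\Lambda\bigl(\iota_Tz(w),\,\iota_Tz(sw)\bigr).
\]
By (C2) and Part 1 of Lemma \ref{form},
\[
Y(\emptyset)=\sum_{F,G}\Omega_{F,G}\,\Lambda(F,G)=\vk(\Omega).
\]
We will repeatedly use the following consequence of (S2):
\begin{equation}\label{inv}
\iota_Hz(ws_u)=\iota_Hz(w)\qquad\mbox{whenever } u\in H\subseteq V.
\end{equation}

We claim that $Y(T)=Y(T')$ whenever $T'=T\cup\{v\}$ with $v\in F_0\setminus T$. Note that $\chi_u(s)=1$ for all $u\in F_0$. Hence $w\mapsto w':=sws_T$ is an involution of $W^T$ that changes the value of $\chi_v$. In other words, it exchanges $W^{T'}$ with its complement in $W^T$. By (\ref{inv}),
\[
\iota_Tz(w')=\iota_Tz(sw)\qquad\mbox{and}\qquad \iota_Tz(sw')=\iota_Tz(w).
\]
Pairing $w$ with $w'$, we obtain
\[
Y(T)=\sum_{w\in W^{T'}}\Bigl[\Lambda\bigl(\iota_Tz(w),\iota_Tz(sw)\bigr)+\Lambda\bigl(\iota_Tz(sw),\iota_Tz(w)\bigr)\Bigr].
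\]
Since $|T|<d$, condition (S3) shows that $\iota_Tz(w)$ and $\iota_Tz(sw)$ are cycles in $C_{d-|T|}$. Part 2 of Lemma \ref{form} therefore yields
\[
Y(T)=\sum_{\substack{\emptyset\neq H\subseteq V\setminus T\\ |H|\le d-|T|}}\ \sum_{w\in W^{T'}}\Lambda\bigl(\iota_{T\cup H}z(w),\,\iota_{T\cup H}z(sw)\bigr).
\]
Suppose that $H$ contains a vertex $u\neq v$. Then $u\notin T'$, so $w\mapsto ws_u$ is a fixed-point-free involution of $W^{T'}$. By (\ref{inv}) it preserves the summand, and so the inner sum is zero. The only remaining set is $H=\{v\}$, and its inner sum is $Y(T')$. This proves the claim.

Applying the claim $d$ times gives
\[
\vk(\Omega)=Y(F_0)=\sum_{w\in W^{F_0}}z_{F_0}(w)\,z_{F_0}(sw).
\]
The set $W^{F_0}$ contains exactly one element of each coset $c\in W/W_{F_0}$, and $z_{F_0}$ is constant on these cosets. Thus the last sum equals $\sum_cz_{F_0}(c)z_{F_0}(sc)$. The terms of $c$ and $sc$ cancel unless $sc=c$. By Lemma \ref{fixed}, what is left is $z_{F_0}(w_0)^2=z_{F_0}(w_0)$.
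\hfill$\square$

\section{Orders reversed by an involution}

To apply Proposition \ref{parity}, we need cycles that $s$ moves almost entirely off themselves. These will come from the following lemma.

\begin{lemma}\label{order}
Let $\Gamma$ be a residually torsion-free nilpotent group. Let $\sigma$ be an automorphism of $\Gamma$ such that $\sigma^2=\mathrm{id}$ and $\sigma$ fixes only the identity. Then there is a Conradian left order $P$ on $\Gamma$ with $\sigma(P)=P^{-1}$.
\end{lemma}

\begin{proof}
We first show that every nontrivial $\sigma$-invariant subgroup $H$ admits a nonzero homomorphism $\varphi:H\to\Q$ with $\varphi\circ\sigma=-\varphi$.

Choose $1\neq h\in H$ and put $g=h^{-1}\sigma(h)$. Then $g\neq1$ and $\sigma(g)=g^{-1}$. Let $H=H^{(1)}\supseteq H^{(2)}\supseteq\cdots$ be the lower central series of $H$. The element $g$ survives in a torsion-free nilpotent quotient of $H$. So there is a largest $j$ such that $H^{(j)}$ contains a positive power of $g$. This power has a nonzero image in $(H^{(j)}/H^{(j+1)})\otimes\Q$, and $\sigma$ sends that image to its negative.

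Let $M=(H/H^{(2)})\otimes\Q$. Iterated commutators give a $\sigma$-equivariant surjection $M^{\otimes j}\to(H^{(j)}/H^{(j+1)})\otimes\Q$. Hence $\sigma$ acts nontrivially on $M$, and so $M$ has a nonzero $(-1)$-eigenspace. Any nonzero linear functional on $M$ that vanishes on the $(+1)$-eigenspace gives the required $\varphi$.

Now define $\sigma$-invariant subgroups $H_\alpha$ by transfinite recursion, starting with $H_0=\Gamma$. If $H_\alpha\neq\{1\}$, choose $\varphi_\alpha:H_\alpha\to\Q$ as above and let $H_{\alpha+1}=\ker\varphi_\alpha$. At limit ordinals, take intersections. The chain decreases strictly, so it reaches $\{1\}$. Each $g\neq 1$ therefore lies in $H_\alpha\setminus H_{\alpha+1}$ for a unique $\alpha$. We put $g$ in $P$ if $\varphi_\alpha(g)>0$.

By construction, $\Gamma$ is the disjoint union of $P$, $P^{-1}$, and $\{1\}$, and $\sigma(P)=P^{-1}$. Given $g,h\in P$, let $\alpha$ be the smaller of their two indices. Then $g,h\in H_\alpha$, and the numbers $\varphi_\alpha(g)$ and $\varphi_\alpha(h)$ are nonnegative and not both zero. Consequently,
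\[
\varphi_\alpha(gh)=\varphi_\alpha(g^{-1}hg^2)=\varphi_\alpha(g)+\varphi_\alpha(h)>0 .
\]
Thus $gh\in P$ and $g^{-1}hg^2\in P$, so $P$ is a Conradian left order.
\end{proof}

The order depends on the involution, but by Theorem \ref{grater} the division ring $\D$ does not. We may therefore choose the order after the stress is given.

\medskip\noindent\textit{Proof of Theorem \ref{stress-free}: }
Suppose that $\omega$ is a $\D$-stress with $\omega_{F_0}(w_0)\neq0$ for some facet $F_0$ and some $w_0\in W$. Let $s=w_0s_{F_0}w_0^{-1}$, and let $\sigma(\gamma)=s\gamma s$ for $\gamma\in\Gamma$. By Lemmas \ref{fixed} and \ref{order}, there is a Conradian left order $P$ on $\Gamma$ with $\sigma(P)=P^{-1}$. Thus $\gamma<\gamma'$ if and only if $\sigma(\gamma)>\sigma(\gamma')$.

By Theorem \ref{grater}, $N=\F((\Gamma,P))$ is a left $\D$-module. Let $x=\omega_{F_0}(w_0)^{-1}\cdot1\in N$, where $1$ is the series whose only term is the identity of $\Gamma$. Then $\eta_F(w):=\omega_F(w)\,x$ defines an $N$-stress with $\eta_{F_0}(w_0)=1$. Let $z_F(w)\in\F$ be the coefficient of the identity in $\eta_F(w)$. Then $z$ is a mod $2$ cycle, and $z_{F_0}(w_0)=1$.

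We check the finiteness hypothesis of Proposition \ref{parity}. Fix $q\in W$. By (S1), $z_F(\gamma^{-1}q)$ is the coefficient of $\gamma$ in $\eta_F(q)$. Hence
\[
S_q:=\{\gamma\in\Gamma: z(\gamma^{-1}q)\neq0\}
\]
is the union of the supports of the finitely many series $\eta_F(q)$, and so it is well-ordered.

For $w=\gamma^{-1}q$, we have $sw=\sigma(\gamma)^{-1}sq$. So $z(w)$ and $z(sw)$ are both nonzero exactly when $\gamma\in S_q\cap\sigma(S_{sq})$. Since $\sigma$ reverses the order, this intersection is well-ordered both by $<$ and by $>$. It is therefore finite. As $\Gamma$ has finitely many cosets $\Gamma q$, the hypothesis holds.

Proposition \ref{parity} now gives a symmetric cycle $\Omega$ with $\vk(\Omega)=1$. This contradicts the vanishing of the van Kampen obstruction.
\hfill$\square$

\section{$\ell^2$-Betti numbers and face numbers}

\subsection{The conjecture of Davis and Okun}

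\begin{theorem}\label{main}
Let $\Delta$ be a flag complex of dimension $d-1\geq1$ whose mod $2$ van Kampen obstruction vanishes. Then
\[
b_d^{(2)}(W_\Delta;\F)=0\qquad\mbox{and}\qquad b_d^{(2)}(W_\Delta)=0 .
\]
In particular, Conjecture \ref{conj} holds for all topological embeddings.
\end{theorem}

\begin{proof}
The space of $\D$-stresses is $H_d(\Gamma;\D)$, so the first equality is Theorem \ref{stress-free}. The second follows from a known comparison between characteristics (see \cite{AOS1}). We include the argument.

Orient the cubes of $\Sigma$ in a $\Gamma$-invariant way. The square-summable $d$-cycles form the kernel of an $m'\times m$ matrix $\widetilde A$ over $\Z\Gamma$, acting on $\ell^2(\Gamma)^m$. The reduction of $\widetilde A$ modulo $2$ is the matrix $A$ of Section 3.2. By Theorem \ref{stress-free}, $A$ has a left inverse over $\D\subseteq\F((\Gamma,P_0))$.

Let $\mathcal O$ be the ring of formal sums $\sum c_\gamma\gamma$ with $2$-adic integer coefficients such that, for every $k$, the reduction modulo $2^k$ has well-ordered support with respect to $P_0$. This ring is $2$-adically complete and has no $2$-torsion, and $\mathcal O/2\mathcal O=\F((\Gamma,P_0))$ is a division ring. Thus every nonzero element of $\mathcal O$ is a power of $2$ times a unit. So $E=\mathcal O[1/2]$ is a division ring that contains $\Q\Gamma$.

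Lift a left inverse of $A$ to a matrix $B$ over $\mathcal O$. Then $B\widetilde A\equiv I\pmod 2$, so $B\widetilde A$ is invertible by completeness. Hence $\widetilde A$ has rank $m$ over $E$. By Theorem \ref{jaikin}, its von Neumann rank is $m$ as well, and so its kernel has dimension zero.

The last assertion follows from Theorem \ref{vK}.
\end{proof}

\subsection{Face numbers}

\begin{theorem}\label{faces}
Let $\Delta$ be a $K_{d+1}$-free complex of dimension $d-1\geq1$, for instance a flag complex or a balanced complex. If $\Delta$ embeds topologically in $\Sp^{2d-2}$, then
\[
f_{d-1}(\Delta)\le 2f_{d-2}(\Delta).
\]
\end{theorem}

\begin{proof}
By Theorems \ref{vK} and \ref{stress-free}, the matrix $A$ defines an injective map $\D^m\to\D^{m'}$ of right $\D$-vector spaces. Hence $m\le m'$, and the inequality follows from (\ref{sizes}).
\end{proof}

\begin{example}
The constant $2$ is optimal for every $d$. Let $L$ be the join of $d-1$ discrete sets of size $t$, and let $\Delta$ be the suspension of $L$. Then $\Delta$ is both flag and balanced. Since $\dim L=d-2$, the complex $L$ embeds in $\Sp^{2d-3}$, and so $\Delta$ embeds in $\Sp^{2d-2}$. We have $f_{d-1}=2t^{d-1}$ and $f_{d-2}=t^{d-1}+2(d-1)t^{d-2}$, so the ratio tends to $2$ as $t\to\infty$. Triangulations of the $2$-sphere show that the hypothesis on cliques cannot be dropped.
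\end{example}

Summing over sets of colors, as in \cite{KN}, extends the inequality to the lower-dimensional faces of a balanced complex. For a set $T$ of colors, let $f_T$ be the number of faces whose color set is $T$.

\begin{corollary}
Let $2\le k\le d$, and let $\Delta$ be a balanced $(d-1)$-dimensional complex that embeds in $\Sp^{2k-2}$. Then $f_T\le2\sum_{i\in T}f_{T\setminus\{i\}}$ for every set $T$ of $k$ colors. Consequently, $f_{k-1}\le 2(d-k+1)f_{k-2}$.
\end{corollary}

\begin{proof}
If $f_T\neq 0$, apply Theorem \ref{faces} to the subcomplex induced by the vertices with colors in $T$. Then sum over $T$, noting that each set of $k-1$ colors lies in $d-k+1$ sets of $k$ colors.
\end{proof}

\begin{remark}
The prediction of Davis and Okun also covers flag complexes in $\Sp^{2d-2}$ of dimension greater than $d-1$. In that generality it is tied to the Singer conjecture for right-angled Coxeter groups, and we do not prove it. Our argument needs $F_0$ to be a maximal clique. Otherwise $s$ may commute with a nontrivial element of $\Gamma$, and then no order is reversed by $s$. It would be interesting to find a replacement for Lemma \ref{order} in this situation.
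\end{remark}

\end{document}
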